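\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{assumptionA}{Assumption A}
\newtheorem*{assumptionB}{Assumption B}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimH}{\dim_{\rm H}}
\newcommand{\dimB}{\dim_{\rm B}}
\newcommand{\udimB}{\overline{\dim}_{\rm B}}
\newcommand{\lD}{\underline{D}}

\begin{document}

\title{On the dimension of generic hyperbolic sets}
\author{Claude}
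\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37C45; Secondary 28A80, 37D20}
\keywords{Hyperbolic sets, self-affine sets, Hausdorff dimension, singular value pressure.}

\begin{abstract}
We compute the Hausdorff and box dimension of the basic hyperbolic sets of generic diffeomorphisms, on manifolds of any dimension. Every stable and unstable slice has the dimension predicted by the singular value pressure, and the dimension of the set is the sum of the two. This proves the generic form of the Hasselblatt--Schmeling conjecture. The exceptions have infinite codimension: in a generic family with finitely many parameters, the formula holds at every parameter.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The theme of the paper}
Consider the triangular iterated function system (IFS)
\begin{equation}\label{tri}
S_i(x,y)=(cx+u_i,\ a_ix+by+v_i),\qquad i=1,\dots,N,
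\end{equation}
where $0<b<c<1$ and $Nbc<1<Nc$. B\'ar\'any, Rams and Simon \cite{BRS} gave conditions under which the Hausdorff dimension of its attractor equals the affinity dimension $1+\log(Nc)/(-\log b)$. When the images of the unit square are disjoint, this attractor is the stable slice of an affine horseshoe in dimension three (Example~\ref{ex1}). Their theorem is thus a case of a general question: what is the dimension of a hyperbolic set on which the map contracts, or expands, at several different rates?

We answer this question for generic diffeomorphisms. A basic hyperbolic set $\Lambda$ has two analogues $D^s,D^u$ of the affinity dimension, defined in Section~\ref{ssdim}. We prove that, generically, for every $x\in\Lambda$,
\begin{equation}\label{main}
\begin{gathered}
\dimH\big(\Lambda\cap W^s_{\rm loc}(x)\big)=D^s,\qquad \dimH\big(\Lambda\cap W^u_{\rm loc}(x)\big)=D^u,\\
\dimH\Lambda=D^s+D^u,
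\end{gathered}
\end{equation}
and that the box dimensions take the same values. This holds in every dimension and in every class $C^r$, $1\le r\le\infty$. No conformality, domination or bunching is assumed, and the holonomies need not be Lipschitz.

The formula does fail for some maps. We show that a generic family with any finite number of parameters contains no such map. In particular, the Hausdorff dimension varies continuously along a generic family. The precise statement is Theorem~\ref{thm:main}. The upper bounds in \eqref{main} hold for every $C^1$ diffeomorphism, see Theorem~\ref{thm:upper}.

\subsection{History}
On surfaces, \eqref{main} always holds. This goes back to McCluskey and Manning \cite{MM}; see Palis and Viana \cite{PV} for the box dimension and the $C^1$ case. In higher dimensions the Hausdorff dimension of a horseshoe can jump under perturbation \cite{PW,BDV}, so no formula of this kind can hold for all maps. Formulas were obtained for special classes, such as solenoids and horseshoes in $\R^3$ under thinness or transversality assumptions \cite{Bothe,Simon,SS,MPR}.

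Hasselblatt and Schmeling \cite{HS} conjectured that, at least generically or under mild hypotheses, the Hausdorff or upper box dimension of a hyperbolic set is the sum of those of its stable and unstable slices. They proved this for a class of solenoids. The analogous statement for hyperbolic measures is a theorem of Barreira, Pesin and Schmeling \cite{BPS}. It does not settle the problem for sets, because the two slices usually require different measures. Theorem~\ref{thm:main} proves the generic form of the conjecture and also identifies the two summands.

More is known for IFSs and repellers. Falconer \cite{F88} proved that the affinity dimension is attained for almost every translation of a sufficiently contracting affine IFS. B\'ar\'any, Hochman and Rapaport \cite{BHR} replaced ``almost every'' by separation and irreducibility conditions in the plane, and Li, Pan and Zhang \cite{LPZ} did so in every dimension. For nonlinear maps, the zero of the singular value pressure is an upper bound \cite{F94,Zhang,FS1}. Feng and Simon \cite{FS2} showed that it is almost surely attained in certain families, including dominated triangular ones. Li, Pan, Tong and Xu \cite{LPTX} recently proved the formula for classes of surface repellers, including the dominated ones which satisfy a non-integrability condition.

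Our proof uses several earlier ideas. The covering argument of Section~\ref{s:upper} follows \cite{DO,Zhang,FS1}, with balls replaced by neighbourhoods of Lipschitz graphs. Horseshoes with a dominated splitting were used for dimension estimates in \cite{CPZ}. Transversality with respect to translations comes from \cite{F88,FS2}, and random translations of the pieces of a horseshoe appear in \cite{MS}. Section~\ref{ss:stab} rests on conditional entropies in the manner of Ledrappier and Young \cite{LY}, which also underlie \cite{BRS}. Feng \cite{Feng} used such entropies to prove lower semicontinuity of the dimension of measures for affine IFSs.

Two further points make these tools sufficient here. First, we estimate the measure of the set of \emph{leaves} which meet a ball. This avoids holonomies and lets us combine two different invariant measures. Second, we perturb many disjoint horseshoes independently, which removes all exceptional parameters.

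\subsection{The singularity dimensions of a basic set}\label{ssdim}
Let $M$ be a closed Riemannian manifold of dimension $d$, and let $f$ be a $C^1$ diffeomorphism of $M$. A \emph{basic set} is a compact invariant set $\Lambda$ which is hyperbolic, has a dense forward orbit, and equals $\bigcap_{n\in\Z}f^n(\overline V)$ for some open $V\supset\Lambda$. We write $T_\Lambda M=E^s\oplus E^u$, and $d_s,d_u$ for the dimensions of the two bundles. Logarithms are to base $2$.

Let $\mu$ be an ergodic measure on $\Lambda$ with entropy $h_\mu$ and positive Lyapunov exponents $\gamma_1\le\dots\le\gamma_{d_u}$. Let $L_\mu$ be the continuous function on $[0,d_u]$ with $L_\mu(0)=0$ and slope $\gamma_j$ on $(j-1,j)$. By Ruelle's inequality, the equation $L_\mu(\delta)=h_\mu$ has a unique solution, the unstable Lyapunov dimension $\dim^u_{\rm L}\mu$. Put
\[
D^u=D^u(f,\Lambda):=\sup_{\mu\text{ ergodic}}\dim^u_{\rm L}\mu,\qquad D^s:=D^u(f^{-1},\Lambda).
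\]
For $0\le\delta<d_u$ and $k=\lfloor\delta\rfloor$, the singular value function is
\[
\phi_n^\delta(x):=\alpha_1\cdots\alpha_k\,\alpha_{k+1}^{\delta-k},
\]
where $\alpha_1\ge\alpha_2\ge\cdots$ are the singular values of $(Df^n|E^u_x)^{-1}$. It is submultiplicative, and $\frac1n\int\log\phi^\delta_n\,d\mu\to-L_\mu(\delta)$. The sub-additive pressure of this sequence equals $\sup_\mu\{h_\mu-L_\mu(\delta)\}$ by \cite{CFH}, so $D^u$ is its zero.

\subsection{Notation}
The local stable manifold of $x\in\Lambda$ is
\[
W^s_\beta(x):=\{y\in M:\operatorname{dist}(f^nx,f^ny)\le\beta\text{ for all }n\ge0\},
\]
and $W^u_\beta(x)$ is defined using $f^{-1}$. The \emph{slices} of $\Lambda$ are the sets $\Lambda\cap W^s_\beta(x)$ and $\Lambda\cap W^u_\beta(x)$, where $x\in\Lambda$ and $\beta>0$ is sufficiently small.

For an open set $V\subset M$, let $\mathcal U_V$ be the set of $C^1$ diffeomorphisms $g$ for which $\Lambda_g:=\bigcap_n g^n(\overline V)$ is a basic set contained in $V$. By structural stability, $\mathcal U_V$ is open in the $C^1$ topology. We abbreviate $D^u(g,\Lambda_g)$ to $D^u(g)$. Every basic set of every diffeomorphism is obtained in this way with $V$ in a fixed countable collection, namely the finite unions of elements of a countable base.

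A \emph{$C^r$ family with $q$ parameters} is a $C^r$ map $(\lambda,x)\mapsto f_\lambda(x)$ from $[0,1]^q\times M$ to $M$ such that each $f_\lambda$ is a diffeomorphism. These families form a Baire space in the $C^r$ topology. For $q=0$ this space is $\operatorname{Diff}^r(M)$.

\subsection{A Frostman condition for leaves}
All our lower bounds come from the following property.

\begin{definition}
A basic set $\Lambda$ satisfies $F^u(\delta)$ if there are $\beta,C>0$ and a non-zero finite Borel measure $\nu$ on $\Lambda$ such that
\[
\nu\{x\in\Lambda: W^s_\beta(x)\cap B\ne\emptyset\}\le C\rho^\delta
\]
for every $\rho>0$ and every closed ball $B\subset M$ of radius $\rho$. For $f\in\mathcal U_V$, let $\lD^u(f)$ be the supremum of those $\delta\ge0$ for which $\Lambda_g$ satisfies $F^u(\delta)$ for all $g$ in some $C^1$ neighbourhood of $f$. We define $F^s(\delta)$ and $\lD^s(f)$ using $f^{-1}$.
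\end{definition}

By definition, $\lD^u$ and $\lD^s$ are lower semicontinuous on $\mathcal U_V$.

\begin{lemma}\label{frost}
If $\Lambda$ satisfies $F^u(\delta)$, then every unstable slice has Hausdorff dimension at least $\delta$. If it also satisfies $F^s(\delta')$, then $\dimH\Lambda\ge\delta+\delta'$.
\end{lemma}

\begin{proof}
Let $\nu$ be the measure in $F^u(\delta)$. Take $x_0\in\operatorname{supp}\nu$, any $y_0\in\Lambda$ and any small $\beta>0$. By transitivity, some orbit segment in $\Lambda$, of length $n\ge1$, starts very near $y_0$ and ends very near $x_0$. Let $X,Y$ be small neighbourhoods of $x_0,y_0$ in $\Lambda$. For $(y,x)\in Y\times X$, shadow the pseudo-orbit made of the past of $y$, this segment and the future of $x$. This gives a continuous map $\Gamma:Y\times X\to\Lambda$ with
\[
\Gamma(y,x)\in W^u_\beta(y)\cap f^{-n}W^s_\beta(x).
\]
If $\Gamma(y,x)$ lies in a ball $B$ of radius $\rho$, then $W^u_\beta(y)$ meets $B$, and $W^s_\beta(x)$ meets $f^nB$, which has diameter $O(\rho)$. Hence the image of $\nu|_X$ under $\Gamma(y_0,\cdot)$ gives mass $O(\rho^\delta)$ to $B$. It is carried by $\Lambda\cap W^u_\beta(y_0)$, so the first claim follows from the mass distribution principle.

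For the second claim, let $\nu'$ be the measure in $F^s(\delta')$ and choose $y_0\in\operatorname{supp}\nu'$. Then $\Gamma_*(\nu'|_Y\times\nu|_X)$ gives mass $O(\rho^{\delta+\delta'})$ to $B$.
\end{proof}

\section{Theorems of Katok, Avila--Crovisier--Wilkinson and Parry}

We use the classical theory of basic sets (expansivity, shadowing, structural stability and the variational principle) as presented in \cite{KH}. A \emph{horseshoe} is an infinite, totally disconnected basic set. It is topologically conjugate to an irreducible subshift of finite type. We need the following refinement of Katok's approximation theorem \cite{Katok}.

\begin{theorem}[{\cite[Theorem 3.3]{ACW}}]\label{acw}
Let $\mu$ be an ergodic hyperbolic measure of positive entropy for a $C^2$ diffeomorphism $f$, and let $\eps>0$. There is a horseshoe $K$ in the $\eps$-neighbourhood of $\operatorname{supp}\mu$ with the following properties.
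\begin{enumerate}
\item $h_{\rm top}(f|K)>h_\mu-\eps$.
\item There is a continuous invariant splitting $T_KM=\bigoplus_\chi E_\chi$, indexed by the Lyapunov exponents of $\mu$, where $\dim E_\chi$ is the multiplicity of $\chi$.
\item For some $n\ge1$, all unit vectors $v\in E_\chi$ satisfy $2^{n(\chi-\eps)}\le|Df^nv|\le2^{n(\chi+\eps)}$.
\end{enumerate}
\end{theorem}

The next statement collects standard consequences of the Perron--Frobenius theorem, see \cite[Chapters 4 and 13]{LM}.

\begin{theorem}\label{parry}
Let $\Sigma$ be an irreducible subshift of finite type with entropy $h(\Sigma)$. It has at most $C2^{nh(\Sigma)}$ words of length $n$, and every proper subshift has smaller entropy. It carries an ergodic measure $\PP$ of entropy $h(\Sigma)$, the Parry measure, such that for every word $w$ of length $n$
\[
\PP\big(i_1\dots i_n=w\mid (i_p)_{p\le0}\big)\le C2^{-nh(\Sigma)}.
\]
If $\Sigma$ is a vertex shift, then the number of closed paths of length $n$ at a given vertex is at least $C^{-1}2^{nh(\Sigma)}$ for all large multiples $n$ of the period.
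\end{theorem}

\section{The upper bound}\label{s:upper}

\begin{theorem}\label{thm:upper}
Let $\Lambda$ be a basic set of a $C^1$ diffeomorphism. Every unstable slice has upper box dimension at most $D^u$, every stable slice has upper box dimension at most $D^s$, and $\udimB\Lambda\le D^s+D^u$.
\end{theorem}

For $w=w^u+w^s\in T_xM$, $x\in\Lambda$, put $\|w\|:=\max\{|w^u|,|w^s|\}$. Fix $R_0$ smaller than the injectivity radius. We call a set $S\subset\Lambda$ of diameter at most $R_0$ \emph{$\rho$-thin} if
\[
|w^u|\le2\rho+\tfrac23\|w\|\qquad\text{whenever } w=\exp_y^{-1}z,\quad y,z\in S.
\]

\begin{lemma}\label{thin}
If $\delta>D^u$, then $\Lambda$ can be covered by $O(\rho^{-\delta})$ sets which are $\rho$-thin, as $\rho\to0$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:upper} modulo Lemma~\ref{thin}]
If $y,z$ lie in one unstable slice, then $\|w\|=|w^u|$. So a $\rho$-thin set meets the slice in a set of diameter $O(\rho)$. This gives the bound for unstable slices, and the stable case is symmetric.

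If $y,z$ lie in a set which is $\rho$-thin for $f$ and in a set which is $\rho$-thin for $f^{-1}$, then $\|w\|\le2\rho+\frac23\|w\|$, so $\|w\|\le6\rho$. Intersecting the two covers given by the lemma, we get the bound for $\Lambda$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{thin}]
A \emph{$\rho$-slab} in $T_xM$ is a set $\{v:|v^u-\zeta(v^s)|\le\rho\}$, where $\zeta:E^s_x\to E^u_x$ is $\frac12$-Lipschitz. If $R\le1$ is small, then the points $\exp_xv\in\Lambda$ with $\|v\|\le R$ and $v$ in a given $\rho$-slab form a $\rho$-thin set. Indeed, let $y=\exp_xv$ and $z=\exp_xv'$ be two such points. By continuity of the splitting, $|w^u|$ and $|w^s|$ differ from $|(v'-v)^u|$ and $|(v'-v)^s|$ by at most $\|w\|/9$.

If $D^u=d_u$, we use finitely many base points $x$ and constant functions $\zeta$. So assume that $D^u<\delta<d_u$. Put $T=f^N$ and $\phi=\phi^\delta_N$. Let $\alpha(x)$ be the singular value of $(DT|E^u_x)^{-1}$ with index $\lfloor\delta\rfloor+1$. By Lemma~\ref{press} of the Appendix, there is $c>0$ such that for large $N$ the pressure satisfies $P(T,\log\phi)\le-cN$. We also take $N$ so large that $DT|E^s$ and $(DT|E^u)^{-1}$ have norm at most $\frac14$.

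Decrease $R$, depending on $N$. Then on $\{\|v\|\le R\}$ the map $\exp_{Tx}^{-1}\circ T\circ\exp_x$ agrees with a map $F=A+e$ defined on all of $T_xM$, where $A=DT(x)$ and $e$ is $\frac14$-Lipschitz.

Consider a $\rho$-slab in $T_{Tx}M$, given by $\zeta$. By the contraction principle, the equation
\[
v^u=A^{-1}\big(\zeta(Av^s+e^s(v))-e^u(v)\big)
\]
has a unique solution $v^u=\zeta'(v^s)$, and $\zeta'$ is $\frac12$-Lipschitz. The map $F$ sends the graph of $\zeta'$ into that of $\zeta$. Suppose that $F(v)$ is in the slab, and put $\xi=v^u-\zeta'(v^s)$. Comparing $F(v)$ with $F(v-\xi)$ gives
\[
\rho\ge|A\xi|-\tfrac38|\xi|\ge\tfrac12|A\xi|.
\]
The ellipsoid $\{\xi\in E^u_x:|A\xi|\le2\rho\}$ is covered by at most $C_0\phi(x)\alpha(x)^{-\delta}$ balls of radius $\alpha(x)\rho$, where $C_0$ depends only on $d$. Hence the preimage of a $\rho$-slab is covered by that many $\alpha(x)\rho$-slabs.

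Write $\phi^{(n)}$ and $\alpha^{(n)}$ for the products of $\phi$ and $\alpha$ over $x,Tx,\dots,T^{n-1}x$. Start from a $1$-slab at $T^nx$ and pull back $n$ times. For a fixed small $R'$, we find that the Bowen ball
\[
\{y\in\Lambda:\operatorname{dist}(T^jx,T^jy)\le R'\text{ for }0\le j\le n\}
\]
is covered by at most $C_0^n\phi^{(n)}(x)\alpha^{(n)}(x)^{-\delta}$ sets which are $\alpha^{(n)}(x)$-thin.

Given $\rho<1$, let $n(x)$ be the least $n$ with $\alpha^{(n)}(x)\le\rho$. Then $\alpha^{(n(x))}(x)\ge\rho\min\alpha$. Let $X_n$ be a maximal subset of $\{x:n(x)=n\}$ whose points are $R'$-separated by $T^0,\dots,T^n$. By the pressure bound, $\sum_{x\in X_n}\phi^{(n)}(x)\le C2^{-cNn/2}$, with $C$ independent of $n$ and $\rho$. The Bowen balls around the points of the sets $X_n$ cover $\Lambda$. So the number of $\rho$-thin sets needed is at most
\[
C'\rho^{-\delta}\sum_nC_0^n2^{-cNn/2}.
\]
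The series converges if $N$ was chosen large enough.
\end{proof}

\section{Generic families}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $1\le r\le\infty$ and $q\ge0$. There is a residual set of $C^r$ families $(f_\lambda)_{\lambda\in[0,1]^q}$ such that for every $\lambda$ and every basic set $\Lambda$ of $f_\lambda$:
\begin{enumerate}
\item every stable slice has Hausdorff and box dimension $D^s$, and every unstable slice has Hausdorff and box dimension $D^u$;
\item $\dimH\Lambda=\dimB\Lambda=D^s+D^u$;
\item the Hausdorff dimension of the continuation $\Lambda_g$ of $\Lambda$ is continuous at $g=f_\lambda$ in the $C^1$ topology.
\end{enumerate}
If $r\ge2$, the same holds within the families which preserve a given smooth volume form or symplectic form.
\end{theorem}

We derive it from a local statement, which is proved in Section~\ref{s:prop}.

\begin{proposition}\label{key}
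Let $f\in\mathcal U_V$ be $C^2$, let $0<\delta<D^u(f)$ and let $q\ge0$. There are a $C^2$ neighbourhood $\mathcal U$ of $f$, a cube $I$ centred at the origin of a Euclidean space, and a $C^\infty$ family of diffeomorphisms $(\Psi_t)_{t\in I}$ with $\Psi_0={\rm id}$, such that the following holds. If $(g_\lambda)_{\lambda\in X}$ is a $C^2$ family in $\mathcal U$ over a closed box $X\subset\R^q$, then for Lebesgue almost every $t\in I$,
\[
\lD^u(\Psi_t\circ g_\lambda)\ge\delta\qquad\text{for all }\lambda\in X.
\]
The maps $\Psi_t$ can be chosen to preserve a given smooth volume form or symplectic form.
\end{proposition}

\subsection{The proof of Theorem \ref{thm:main} modulo Proposition \ref{key}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{frost} and Theorem~\ref{thm:upper}, the Hausdorff and the lower and upper box dimensions of each unstable slice lie in $[\lD^u,D^u]$. The same is true for stable slices with $[\lD^s,D^s]$, and for $\Lambda$ with $[\lD^s+\lD^u,D^s+D^u]$. The left endpoints are lower semicontinuous. The right endpoints are upper semicontinuous by Lemma~\ref{press}. So (1)--(3) hold at every map for which $\lD^u=D^u$ and $\lD^s=D^s$. Inversion is a homeomorphism of the space of families, so it is enough to treat the first equality.

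Write $\mathcal U_V$ as a countable union of sets $\mathcal K$ which are closed in $\operatorname{Diff}^1(M)$. For $\eps_0>0$, the set
\[
\mathcal Z:=\{g\in\mathcal K:D^u(g)-\lD^u(g)\ge\eps_0\}
\]
is closed. Hence the families which avoid $\mathcal Z$ form an open set. Countably many choices of $V,\mathcal K,\eps_0$ suffice, so it remains to prove that this open set is dense.

Take a family $(f_\lambda)$. If $r=1$, we first approximate it by a $C^2$ family. To each parameter $\lambda_0$ we attach a closed box $X$ which is a neighbourhood of $\lambda_0$ in $[0,1]^q$, as follows.

If $f_{\lambda_0}\notin\mathcal Z$, we choose $X$ so that the family avoids $\mathcal Z$ over $X$. If $f_{\lambda_0}\in\mathcal Z$, we apply Proposition~\ref{key} to $f_{\lambda_0}$ with $\delta=D^u(f_{\lambda_0})-\eps_0/3>0$. We shrink the open set $\mathcal U$ and the cube $I$ so that
\[
D^u(\Psi_t\circ g)<D^u(f_{\lambda_0})+\eps_0/3\qquad(g\in\mathcal U,\ t\in I),
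\]
and choose $X$ so that $f_\lambda\in\mathcal U$ for $\lambda\in X$. Every family close to $(f_\lambda)$ can then be made to avoid $\mathcal Z$ over $X$, by composing it with some $\Psi_t$ with $t$ arbitrarily small.

Finitely many of these boxes cover $[0,1]^q$. Avoiding $\mathcal Z$ over a box is an open condition, so we may treat the boxes one after another by smaller and smaller perturbations. This proves density. The argument applies unchanged to volume preserving or symplectic families when $r\ge2$.
\end{proof}

The proposition also gives the meaning of $D^s+D^u$ at an exceptional map.

\begin{corollary}\label{env}
Let $r\ge2$ and let $f\in\mathcal U_V$ be $C^r$. Then, in the $C^r$ topology,
\[
\limsup_{g\to f}\dimH\Lambda_g=D^s(f)+D^u(f).
\]
\end{corollary}

\begin{proof}
The upper bound follows from Theorem~\ref{thm:upper} and Lemma~\ref{press}. By Proposition~\ref{key} with $q=0$, for every $\delta<D^u(f)$ the open set $\{\lD^u>\delta\}$ is dense in a $C^r$ neighbourhood of $f$. The same holds for $\lD^s$. Intersect the two sets and apply Lemma~\ref{frost}.
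\end{proof}

\section{The proof of Proposition \ref{key}}\label{s:prop}

\subsection{Further notation}\label{ss:model}
Choose an ergodic measure $\mu$ on $\Lambda=\Lambda_f$ and numbers
\[
\delta<\delta_1<\delta_2<\dim^u_{\rm L}\mu.
\]
Then $h_\mu>L_\mu(\delta_2)>0$. Let $\chi_0$ be the largest negative exponent of $\mu$. Let $\chi_1<\dots<\chi_\ell$ be the distinct positive exponents, with multiplicities $d_1,\dots,d_\ell$, and put $d_0=d_s$. Fix $\eps>0$ such that $10\eps$ is smaller than $1$, $|\chi_0|$, $\chi_1$ and all the gaps $\chi_{m+1}-\chi_m$, and such that
\begin{equation}\label{epsch}
L_\mu(\delta_2)+3\eps d<h_\mu-2\eps,\qquad C_*\eps<\delta_1-\delta.
\end{equation}
Here $C_*$ is the constant of Proposition~\ref{stab} below. It depends only on $\chi_1,\dots,\chi_\ell$ and $h_{\rm top}(f|\Lambda)$.

Write $\R^d=\R^{d_0}\oplus\dots\oplus\R^{d_\ell}$. We call a block diagonal matrix \emph{admissible} if its block $0$ has norm at most $2^{\chi_0+\eps}$ and, for $m\ge1$, the singular values of its block $m$ lie in $[2^{\chi_m-\eps},2^{\chi_m+\eps}]$. For $0\le m\le\ell$, let $|v|_{\le m}$ and $|v|_{>m}$ be the Euclidean norms of the two corresponding parts of $v$. Put
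\[
\psi_m(v):=|v|_{\le m}-|v|_{>m},\qquad
\omega_m(p):=2^{-p(\chi_{m+1}-2\eps)}\ \ (m<\ell),\qquad\omega_\ell(p):=0.
\]
The following lemma is proved in the Appendix.

\begin{lemma}\label{lin}
There are $\eta_0,C_1>0$ and $0<\theta<1$ with the following properties. Let each matrix $A_p$ be within $\eta_0$ of an admissible matrix, and let $0\le m\le\ell$.
\begin{enumerate}
\item $\psi_m(A_pv)\le2^{\chi_m+2\eps}\psi_m(v)$ for all $v\in\R^d$.
\item If $v_{p+1}=A_pv_p$ for $0\le p<k$, then for $0\le p\le k$,
\[
|v_p|\le2\max\big\{2^{p(\chi_m+2\eps)}|v_0|,\ \omega_m(k-p)|v_k|\big\}.
\]
\item If $(u_p)_{p\in\Z}$ is bounded and $u_{p+1}=A_pu_p+\xi_{p+1}$, then
\[
|u_p|\le C_1\sup_{p'}\theta^{|p-p'|}|\xi_{p'}|.
\]
\end{enumerate}
\end{lemma}

Put $c_1=2^{-\chi_\ell-1}$. Fix $0<\eta\le\eta_0$ and an integer $n_1$ such that
\begin{equation}\label{etach}
4C_1(\eta+\theta^{n_1})\le c_1/2.
\end{equation}

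Apply Theorem~\ref{acw} with an error at most $\eps/4$, so small that $K\subset V$. Then $K\subset\Lambda$. On each bundle $E_\chi$ we use the Euclidean norm
\[
|v|_*^2=\sum_{n\in\Z}2^{-2n\chi-\eps|n|}|Df^nv|^2,
\]
and we declare the bundles orthogonal. In this norm $Df$ multiplies lengths in $E_\chi$ by factors in $[2^{\chi-\eps/2},2^{\chi+\eps/2}]$.

Let $\pi_f:\Sigma\to K$ be a conjugacy from an irreducible vertex shift $(\Sigma,\sigma)$. Passing to a higher block presentation, we can make the sets $K_a=\pi_f\{\ii:i_0=a\}$ as small as we wish. For each symbol $a$ take a chart $\kappa_a$ centred at a point of $K_a$. We require that its derivative at this point is an isometry for $|\cdot|_*$ which sends $E^s$ to $\R^{d_0}$ and $E_{\chi_m}$ to $\R^{d_m}$. We obtain these charts from a fixed finite atlas by affine changes of coordinates. If a volume or symplectic form is given, we use an atlas in which it has constant coefficients.

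The second derivatives of the maps $\kappa_b\circ f\circ\kappa_a^{-1}$ are smaller than a constant $C_2$ which does not depend on the presentation. Let $B(R)$ be the closed ball of radius $R$ about $0\in\R^d$. Choose $R$ small, in particular so that
\begin{equation}\label{Rch}
8C_1C_2R\sum_{j\ge1}2^{-j\eps}\le c_1/4,
\end{equation}
and then make the sets $K_a$ small compared with $R$. By uniform continuity and structural stability, all $g$ in an open $C^1$ neighbourhood $\mathcal W\subset\mathcal U_V$ of $f$ satisfy the following conditions.

\begin{assumptionA}\

(A1) For each edge $ab$, the map $G_{ab}:=\kappa_b\circ g\circ\kappa_a^{-1}$ is defined on $B(3R)$, and there $\|DG_{ab}-\Delta_{ab}\|\le\eta$ for a fixed admissible matrix $\Delta_{ab}$.

(A2) The continuation $\pi_g:\Sigma\to\Lambda_g$ of $\pi_f$ is injective, and
\[
z_p(\ii):=\kappa_{i_p}\big(g^p\pi_g\ii\big)\in B(R/2)\qquad(\ii\in\Sigma,\ p\in\Z).
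\]
\end{assumptionA}

A \emph{chart orbit} of $g$ along $\ii$ is a sequence $x_p\in B(R)$ with $x_{p+1}=G_{i_pi_{p+1}}(x_p)$. As long as two chart orbits follow the same symbols, their difference satisfies $v_{p+1}=A_pv_p$, where $A_p$ is an average of $DG_{i_pi_{p+1}}$ over a segment. So Lemma~\ref{lin} applies to it. By part (3), $(z_p(\ii))_{p\in\Z}$ is the only two-sided chart orbit along $\ii$. Part (3) also shows that $z_0(\ii)$ is a Lipschitz function of $g\in\mathcal W$ for the $C^0$ distance, uniformly in $\ii$.

\subsection{The perturbations}
Fix an integer $J$ with
\begin{equation}\label{Jch}
J(\delta_2-\delta_1)>q.
\end{equation}
By Lemma~\ref{subsh} of the Appendix, there are irreducible subshifts of finite type $\Sigma_1,\dots,\Sigma_J\subset\Sigma$ and an integer $n_0>n_1$ with the following properties.

\begin{assumptionB}\

(B1) Each of the subshifts has entropy greater than $h_\mu-2\eps$.

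(B2) No word of length $n_0$ occurs in two of them.

(B3) No word of length $n_0$ which occurs in one of them has a period at most $n_1$.
\end{assumptionB}

Let $\mathcal S$ be the set of words of length $n_0+1$ occurring in these subshifts, and write $c_p(\ii)=i_{p-n_0}\dots i_p$. For $c\in\mathcal S$, the compact sets
\[
K_c:=\pi_f\{\ii\in\Sigma_1\cup\dots\cup\Sigma_J:c_0(\ii)=c\}
\]
are pairwise disjoint. We attach to each $c$ a parameter $t_c\in\R^{d_1}\oplus\dots\oplus\R^{d_\ell}$, and put $t=(t_c)_{c\in\mathcal S}$.

Take a $C^\infty$ vector field, linear in $t$, which near each $K_c$ equals the constant $t_c$ in the chart of the last letter of $c$. Such a field is obtained by cutting off the constant fields in disjoint neighbourhoods of the sets $K_c$. In the symplectic case we cut off their Hamiltonians, and in the volume preserving case the primitives of their flux forms. Let $\Psi_t$ be its time-one map, and write $g^t=\Psi_t\circ g$.

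Choose a $C^2$ neighbourhood $\mathcal U\subset\mathcal W$ of $f$ and a cube $I$ of diameter at most $R$. We take them so small that for $g\in\mathcal U$ and $t\in I$ we have $g^t\in\mathcal W$ and $\|D^2G_{ab}\|\le C_2$, and the chart orbits of $g^t$ satisfy
\begin{equation}\label{rec}
z_{p+1}(\ii)=G_{i_pi_{p+1}}\big(z_p(\ii)\big)+t_{c_{p+1}(\ii)}\qquad(\ii\in\Sigma_1\cup\dots\cup\Sigma_J).
\end{equation}
Here $G_{ab}$ refers to $g$. This is possible because $\pi_{g^t}\to\pi_f$ uniformly as $g\to f$ and $t\to0$. By Lemma~\ref{lin}(3), the recursion \eqref{rec} has only one solution in $B(R)$.

Let $\Sigma'$ be one of the $J$ subshifts and $\PP$ its Parry measure. Let $\PP^{(2)}$ be the law of a pair $(\ii,\jj)$ of $\PP$-distributed sequences which agree at all times $p\le0$ and are conditionally independent given this common past. For $g\in\mathcal W$ we define the \emph{correlation sum}
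\[
\mathcal C_{\Sigma'}(g,\rho):=\PP^{(2)}\big\{|z_0(\ii)-z_0(\jj)|\le\rho\big\}.
\]

\subsection{The proof modulo two estimates}

\begin{proposition}\label{corr}
There is $C$ such that $\int_I\mathcal C_{\Sigma'}(g^t,\rho)\,dt\le C\rho^{\delta_2}$ for all $g\in\mathcal U$ and $\rho>0$.
\end{proposition}

\begin{proposition}\label{stab}
If $g\in\mathcal W$ and $\liminf_{\rho\to0}\rho^{-\delta_1}\mathcal C_{\Sigma'}(g,\rho)<\infty$, then $\lD^u(g)\ge\delta_1-C_*\eps$. The constant $C_*$ depends only on $\chi_1,\dots,\chi_\ell$ and $h_{\rm top}(f|\Lambda)$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{key}]
Fix $g\in\mathcal U$. By Proposition~\ref{corr} and Markov's inequality, the event $\mathcal C_{\Sigma'}(g^t,3\rho)>\rho^{\delta_1}$ has normalized Lebesgue measure $O(\rho^{\delta_2-\delta_1})$ in $I$. By \eqref{rec}, it depends only on those $t_c$ for which $c$ occurs in $\Sigma'$. By (B2), the $J$ events are independent. So they all occur with probability $O(\rho^{J(\delta_2-\delta_1)})$, uniformly in $g$.

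Now consider the family $(g_\lambda)$. Let $Y_\rho$ be the set of $t\in I$ for which there exists $\lambda\in X$ with $\mathcal C_{\Sigma'}(g^t_\lambda,\rho)>\rho^{\delta_1}$ for all $J$ choices of $\Sigma'$. The points $z_0(\ii)$ are uniformly Lipschitz in $\lambda$. So $X$ contains a net of $O(\rho^{-q})$ points such that passing from $\lambda$ to the nearest net point $\lambda'$ moves each $z_0(\ii)$ by at most $\rho$. Then
\[
\mathcal C_{\Sigma'}(g^t_{\lambda'},3\rho)\ge\mathcal C_{\Sigma'}(g^t_\lambda,\rho).
\]
Therefore $Y_\rho$ has outer measure $O(\rho^{J(\delta_2-\delta_1)-q})$.

By \eqref{Jch} and the Borel--Cantelli lemma, almost every $t$ belongs to only finitely many of the sets $Y_{2^{-n}}$. Take such a $t$ and any $\lambda\in X$. For at least one $\Sigma'$ we have $\mathcal C_{\Sigma'}(g^t_\lambda,2^{-n})\le2^{-n\delta_1}$ for infinitely many $n$. Proposition~\ref{stab} and \eqref{epsch} give $\lD^u(g_\lambda^t)\ge\delta$.
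\end{proof}

\subsection{The transversality estimate}

\begin{lemma}\label{trans}
Let $g\in\mathcal U$ and $k\ge0$. Suppose that $\ii,\jj\in\Sigma'$ agree at all times $p\le k$, and that $i_{k+1}\ne j_{k+1}$. Then the set of $t\in I$ for which the chart orbits of $g^t$ satisfy $|z_0(\ii)-z_0(\jj)|\le\rho$ has measure at most
\[
C\prod_{m=1}^\ell\min\big\{1,\rho\,2^{k(\chi_m+3\eps)}\big\}^{d_m},
\]
where $C$ does not depend on $g,\ii,\jj,k,\rho$.
\end{lemma}

\begin{proof}
Put $c=c_{k+1}(\jj)$. We first observe that $c$ does not occur in $\ii$ or $\jj$ with last letter at a time $p$ such that $0<|p-k-1|\le n_1$. An occurrence in $\jj$, or in the common past, would give $c$ the period $|p-k-1|$. An occurrence in $\ii$ with $p>k+1$ would give this period to the first $n_0$ letters of $c$, since the sequences agree up to time $k$. Both contradict (B3). Also, $c_{k+1}(\ii)\ne c$.

Fix all the parameters except $t_c$. Let $S$ be the compact set of values of $t_c$ for which $|z_0(\ii)-z_0(\jj)|\le\rho$. We claim that for $1\le m\le\ell$,
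\begin{equation}\label{claim}
t_c,t_c'\in S,\ \ \tau:=t_c'-t_c\in\R^{d_1}\oplus\dots\oplus\R^{d_m}\quad\Longrightarrow\quad|\tau|\le C\rho\,2^{k(\chi_m+3\eps)}.
\end{equation}
This implies the lemma. Indeed, let $S_m$ be the projection of $S$ to $\R^{d_m}\oplus\dots\oplus\R^{d_\ell}$. By \eqref{claim}, the fibres of $S_m$ over the blocks $m+1,\dots,\ell$ have diameter at most $C\min\{1,\rho2^{k(\chi_m+3\eps)}\}$. Apply Fubini's theorem for $m=1,\dots,\ell$, and then integrate over the other parameters.

Since $|\tau|\le R$, in proving \eqref{claim} we may assume that $\rho2^{k(\chi_m+3\eps)}\le R$. Let $x_p,y_p$ be the chart orbits along $\ii,\jj$ for $t_c$, and let $x'_p,y'_p$ be those for $t'_c$. Put
\[
\dot x_p=x'_p-x_p,\qquad\dot y_p=y'_p-y_p,
\]
and for $p\le k$ put $v_p=y_p-x_p$ and $w_p=\dot y_p-\dot x_p$. Note that $|v_0|\le\rho$ and $|w_0|\le2\rho$. We bound $\psi_m(w_k)$ from below and from above.

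By \eqref{rec}, $\dot x$ and $\dot y$ solve equations as in Lemma~\ref{lin}(3). The forcing term is $\tau$ at the occurrences of $c$, and zero elsewhere. Hence
\begin{equation}\label{xdot}
|\dot x_p|\le C_1|\tau|\quad\text{for all }p,\qquad|\dot x_k|\le C_1\theta^{n_1}|\tau|.
\end{equation}
Write $\Delta_p=\Delta_{j_pj_{p+1}}$. Define $u_p=0$ for $p>k$, $u_k=-\Delta_k^{-1}\tau$, and $u_p=\Delta_p^{-1}u_{p+1}$ for $p<k$, where the inverses are taken on the unstable blocks. Then $|u_p|\le|\tau|$ and $\psi_m(u_k)=|u_k|\ge c_1|\tau|$. The forcing term of $\dot y-u$ consists of $(A_p-\Delta_p)u_p$ and of the occurrences of $c$ in $\jj$ at times other than $k+1$. So
\[
|\dot y_k-u_k|\le C_1(\eta+\theta^{n_1})|\tau|.
\]
Since $\psi_m$ is $2$-Lipschitz, \eqref{xdot} and \eqref{etach} give
\begin{equation}\label{low}
\psi_m(w_k)\ge c_1|\tau|/2.
\end{equation}

For $0\le p<k$, both sequences use the same map $G=G_{i_pi_{p+1}}$ and the same translation in \eqref{rec}. Thus $v_{p+1}=G(y_p)-G(x_p)$. By Lemma~\ref{lin}(2) and our assumption on $\rho$,
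\[
|v_p|\le4R\,2^{-(k-p)(\chi_m+3\eps)}.
\]
Moreover,
\begin{align*}
w_{p+1}&=\big[G(y'_p)-G(x'_p+v_p)\big]+\big[G(x'_p+v_p)-G(x'_p)-G(x_p+v_p)+G(x_p)\big]\\
&=A_pw_p+e_p,
\end{align*}
where $A_p$ is an average of $DG$ over a segment in $B(3R)$, and
\[
|e_p|\le C_2|v_p||\dot x_p|\le4C_1C_2R\,|\tau|\,2^{-(k-p)(\chi_m+3\eps)}.
\]
By Lemma~\ref{lin}(1), $\psi_m(w_{p+1})\le2^{\chi_m+2\eps}\psi_m(w_p)+2|e_p|$. Iterating and using \eqref{Rch}, we obtain
\[
\psi_m(w_k)\le2\rho\,2^{k(\chi_m+2\eps)}+c_1|\tau|/4.
\]
Together with \eqref{low}, this proves \eqref{claim}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{corr}]
The product in Lemma~\ref{trans} has $d_u$ factors of the form $\min\{1,x\}$, counted with multiplicity. Bound the first $\lfloor\delta_2\rfloor$ of them by $x$, the next by $x^{\delta_2-\lfloor\delta_2\rfloor}$, and the rest by $1$. The product is then at most $\rho^{\delta_2}2^{k(L_\mu(\delta_2)+3\eps d)}$.

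By Theorem~\ref{parry} and (B1), the $\PP^{(2)}$-probability that $\ii$ and $\jj$ agree up to time $k$ is $O(2^{-k(h_\mu-2\eps)})$. The sum over $k$ converges by \eqref{epsch}, and Fubini's theorem finishes the proof.
\end{proof}

\subsection{Correlation sums versus the Frostman condition}\label{ss:stab}
It remains to prove Proposition~\ref{stab}. We compare both quantities with one expression $\Phi$ of Ledrappier--Young type. Fix $g\in\mathcal W$, and let $h$ be the entropy of $\Sigma'$. In this subsection, the constants implied by $O_*$ depend only on $\chi_1,\dots,\chi_\ell$ and $h_{\rm top}(f|\Lambda)$.

For $1\le m\le\ell$ and $\ii,\jj\in\Sigma'$, write $\ii\sim_m\jj$ if the two sequences agree at all times $p\le0$ and
\[
|z_{-p}(\ii)-z_{-p}(\jj)|\le4R\,\omega_m(p)\qquad\text{for all }p\ge0.
\]
Geometrically, the two points lie on one strong unstable leaf. The relation $\sim_\ell$ is equality, by (A2). For $m<\ell$, suppose that the inequality holds with some constant in place of $4R$. Apply Lemma~\ref{lin}(2) on the time interval $[-n,0]$ and let $n\to\infty$. We find that it holds with $4R$ as well. Hence $\sim_m$ is a closed equivalence relation, and $\Sigma'/{\sim_m}$ is a compact metrizable space.

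Let $\mathcal F_m$ be the pull-back of the Borel $\sigma$-algebra of this quotient. With the convention $1/\chi_{\ell+1}=0$, define
\[
H_m:=H_\PP(i_1\mid\mathcal F_m),\qquad\Phi:=\sum_{m=1}^\ell(h-H_m)\Big(\frac1{\chi_m}-\frac1{\chi_{m+1}}\Big).
\]
We have $0\le H_m\le h$, since $\mathcal F_m$ contains the past.

For a small scale $\rho=2^{-n}$, with $n$ real, put $k_0=\lceil n/(\chi_1-2\eps)\rceil$. Consider the disjoint intervals of integers
\begin{align*}
W_m&:=\Big\{k:\frac n{\chi_{m+1}-3\eps}<k<\frac n{\chi_m+3\eps}\Big\}\qquad(1\le m<\ell),\\
W_\ell&:=\Big\{k:\eps n<k<\frac n{\chi_\ell+3\eps}\Big\}.
\end{align*}
For $k\in W_m$ we have
\begin{equation}\label{win}
\rho\,2^{k(\chi_m+2\eps)}\le2^{-k\eps},\qquad\omega_m(k)\le\rho\,2^{-k\eps}.
\end{equation}
For large $n$, the remaining times in $[0,k_0)$ form at most $\ell+1$ intervals of total length $O_*(\eps n)$, and
\begin{equation}\label{sumW}
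\sum_m\#W_m\,(h-H_m)=n\Phi+O_*(\eps n).
\end{equation}
Proposition~\ref{stab} follows from the next two lemmas.

\begin{lemma}
Under the assumption of Proposition~\ref{stab}, $\delta_1\le\Phi+O_*(\eps)$.
\end{lemma}

\begin{proof}
Translate the grid of cubes of side $\rho$ in $\R^d$ by a random vector $\Xi$, uniform in $[0,\rho)^d$ and independent of $\ii$. Let $Z$ be the cell which contains $z_0(\ii)$. Let $\mathcal P_k$ be the $\sigma$-algebra generated by $\Xi$ and $(i_p)_{p\le k}$. By Jensen's inequality,
\[
H(Z\mid\mathcal P_0)\ge-\log\mathcal C_{\Sigma'}(g,\sqrt d\rho)\ge\delta_1n-O(1)
\]
along a sequence of values $n\to\infty$.

By Lemma~\ref{lin}(2) with $m=0$, the symbols up to time $k_0$ determine $z_0(\ii)$ to within $4R\omega_0(k_0)\le4R\rho$. So $H(Z\mid\mathcal P_{k_0})=O(1)$, and the chain rule gives
\begin{equation}\label{chain}
H(Z\mid\mathcal P_0)=O(1)+\sum_{0\le k<k_0}\big(h-H(i_{k+1}\mid\mathcal P_k,Z)\big).
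\end{equation}

Let $k\in W_m$, and let $\mathcal G\supset\mathcal P_k$ be generated by $\Xi$ and $\sigma^{-k}\mathcal F_m$. By \eqref{win}, the image under $z_0$ of an atom of $\sigma^{-k}\mathcal F_m$ has diameter at most $4R\rho2^{-k\eps}$. The random grid cuts this image with probability $O(2^{-k\eps})$, and into at most $2^d$ pieces. Thus $H(Z\mid\mathcal G)=o(1)$ as $n\to\infty$, uniformly in $k$. It follows that
\[
H(i_{k+1}\mid\mathcal P_k,Z)\ge H(i_{k+1}\mid\mathcal G)-H(Z\mid\mathcal G)=H_m-o(1).
\]
For the other $k$, the term in \eqref{chain} is at most $h$. By \eqref{sumW}, $H(Z\mid\mathcal P_0)\le n\Phi+O_*(\eps n)$ for large $n$.
\end{proof}

\begin{lemma}
$\lD^u(g)\ge\Phi-O_*(\eps)$.
\end{lemma}

\begin{proof}
For each $m$ there is a continuous family of positive probability vectors $Q_m(\cdot,\ii)$ on the alphabet, constant on the classes of $\sim_m$, such that
\begin{equation}\label{pred}
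\int-\log Q_m(i_1,\ii)\,d\PP(\ii)<H_m+\eps.
\end{equation}
To get it, mix the conditional distribution of $i_1$ given $\mathcal F_m$ with a small multiple of the uniform distribution. Then approximate in $L^1$ by continuous functions on the quotient.

We claim that there are an integer $n_2$ and a $C^1$ neighbourhood $\mathcal V\subset\mathcal W$ of $g$ with the following property. Let $g'\in\mathcal V$, and let $\ii,\jj\in\Sigma'$ agree at the times $-n_2,\dots,0$. Let $(x_p),(y_p)$, $|p|\le n_2$, be chart orbits of $g'$ along $\ii,\jj$ such that
\[
|x_{-p}-y_{-p}|\le4R\,\omega_m(p)+1/n_2\qquad(0\le p\le n_2).
\]
Then
\begin{equation}\label{close}
|\log Q_m(a,\ii)-\log Q_m(a,\jj)|<\eps\qquad\text{for every symbol }a.
\end{equation}
If not, take a limit of counterexamples with $n_2\to\infty$ and $g'\to g$. We obtain two-sided chart orbits of $g$, which must be $z_p(\ii)$ and $z_p(\jj)$ for the limiting sequences. These sequences satisfy $\ii\sim_m\jj$ and violate \eqref{close}, a contradiction.

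By the theorems of Birkhoff and Egorov, there is a compact set $\Omega\subset\Sigma'$ with $\PP(\Omega)>0$ on which the Birkhoff averages of the integrands in \eqref{pred} converge uniformly. For $\ii\in\Omega$ we get
\begin{equation}\label{birk}
\sum_{k\in W_m}-\log Q_m(i_{k+1},\sigma^k\ii)\le\#W_m\,(H_m+\eps)+o(n),
\end{equation}
uniformly in $\ii$. We may assume that $i_0$ is constant on $\Omega$.

Fix $g'\in\mathcal V$. We show that $\nu=(\pi_{g'})_*(\PP|_\Omega)$ satisfies the Frostman condition. Choose $\beta$ so small that the forward orbit of every point of $W^s_\beta(\pi_{g'}\ii)$ gives a chart orbit along $\ii$. Let $B$ be a ball of small radius $\rho=2^{-n}$, and put
\[
\Omega_B:=\{\ii\in\Omega:W^s_\beta(\pi_{g'}\ii)\cap B\ne\emptyset\}.
\]
For each $\ii\in\Omega_B$ choose a point of this intersection, and let $x_p(\ii)$, $p\ge0$, be its chart orbit.

Suppose that $\ii,\jj\in\Omega_B$ agree at the times $0,\dots,k$, where $k\in W_m$. We have $|x_0(\ii)-x_0(\jj)|=O(\rho)$. Lemma~\ref{lin}(2) and \eqref{win} give
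\[
|x_{k-p}(\ii)-x_{k-p}(\jj)|\le4R\,\omega_m(p)+O(2^{-k\eps})\qquad(0\le p\le k).
\]
So for large $n$, \eqref{close} applies to $\sigma^k\ii$ and $\sigma^k\jj$.

We now count the words $i_1\dots i_{k_0}$ with $\ii\in\Omega_B$. By Theorem~\ref{parry}, there are at most $2^{O_*(\eps n)}$ ways to choose the letters $i_{k+1}$ with $k\notin\bigcup_mW_m$. Fix these letters. For every word $u$ which equals $i_1\dots i_k$ for some $\ii\in\Omega_B$, pick one such sequence $\ii^u$. Give the word $i_1\dots i_{k_0}$ the weight
\[
\prod_{m=1}^\ell\ \prod_{k\in W_m}Q_m\big(i_{k+1},\sigma^k\ii^{i_1\dots i_k}\big).
\]
Summing over the free letters from the last to the first, we see that the total weight is at most $1$. By \eqref{close} and \eqref{birk}, each weight is at least $2^{-\sum_m\#W_m(H_m+2\eps)-o(n)}$. Hence there are at most $2^{\sum_m\#W_mH_m+O_*(\eps n)}$ words altogether.

Each of these words has probability $O(2^{-k_0h})$, and $k_0\ge\sum_m\#W_m$. By \eqref{sumW},
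\[
\PP(\Omega_B)\le\rho^{\Phi-O_*(\eps)}
\]
for all small $\rho$, uniformly in $B$. So $\Lambda_{g'}$ satisfies $F^u(\Phi-O_*(\eps))$ for every $g'\in\mathcal V$.
\end{proof}

\section{Examples}

\begin{example}[Horseshoes over triangular self-affine sets]\label{ex1}
Suppose that the maps \eqref{tri} send $[0,1]^2$ to disjoint subsets of its interior. Let $J_1,\dots,J_N\subset(0,1)$ be disjoint closed intervals of length $l$, and let $T_i:J_i\to[0,1]$ be the increasing affine bijections. Define
\[
f(x,y,z)=(S_i(x,y),T_iz)\qquad\text{on }[0,1]^2\times J_i,
\]
and extend $f$ to a diffeomorphism of the $3$-sphere. The product $\Lambda$ of the attractors of $\{S_i\}$ and $\{T_i^{-1}\}$ is a basic set. All ergodic measures on it have the same exponents, so
\[
D^s=1+\frac{\log(Nc)}{-\log b},\qquad D^u=\frac{\log N}{-\log l}.
\]
Thus the formula of \cite{BRS} is the first equality of \eqref{main} for this map.

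If all $a_i$ vanish and all $u_i$ are equal, then the attractor of $\{S_i\}$ lies on a vertical line and has dimension $\log N/(-\log b)<D^s$. So genericity cannot be dropped from Theorem~\ref{thm:main}. By Corollary~\ref{env}, the Hausdorff dimension is discontinuous at this map. By Theorem~\ref{thm:main}, any family through it can be perturbed so that \eqref{main} holds for all parameters.
\end{example}

\begin{example}[Hyperbolic attractors]
If $\Lambda$ is an attractor, then it contains its unstable manifolds, and Theorem~\ref{thm:upper} forces $D^u=d_u$. So in a generic family every hyperbolic attractor satisfies
\[
\dimH\Lambda=\dimB\Lambda=d_u+D^s.
\]
This includes solenoids with any number of contracting directions, with no thinness assumption.
\end{example}

\section{Appendix}

Here we prove the three auxiliary statements used above.

\begin{lemma}\label{press}
The function $D^u$ is upper semicontinuous on $\mathcal U_V$. If $D^u(f)<\delta<d_u$, then there is $c>0$ such that $P(f^N,\log\phi_N^\delta)\le-cN$ for all large $N$.
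\end{lemma}

\begin{proof}
Let $D^u(f)<\delta<d_u$. On the compact set of invariant probability measures on $\Lambda_f$, consider the functions
\[
\mu\mapsto h_\mu+2^{-j}\int\log\phi^\delta_{2^j}\,d\mu.
\]
They are upper semicontinuous by expansivity, and they decrease in $j$. The limit equals $h_\mu-L_\mu(\delta)<0$ at ergodic measures, so it is negative everywhere by the ergodic decomposition. By compactness, one of the functions has a negative maximum. That is, $P(f,\frac1m\log\phi^\delta_m)<0$ for some $m$.

This inequality persists for $g$ near $f$, by structural stability and continuity of $E^u$. It implies $D^u(g)\le\delta$. This proves semicontinuity, which is trivial at maps with $D^u=d_u$.

Submultiplicativity gives $\log\phi_N^\delta\le\frac1m\sum_{j<N}\log\phi^\delta_m\circ f^j+C_m$. Hence
\[
P(f^N,\log\phi_N^\delta)\le N\,P\big(f,\tfrac1m\log\phi^\delta_m\big)+C_m.\qedhere
\]
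\end{proof}

\begin{proof}[Proof of Lemma~\ref{lin}]
Write $a=|v|_{\le m}$ and $b=|v|_{>m}$, and let $a',b'$ be the same quantities for $A_pv$. Then
\[
a'\le2^{\chi_m+\eps}a+\eta_0(a+b),\qquad b'\ge2^{\chi_{m+1}-\eps}b-\eta_0(a+b).
\]
For $m=\ell$ we have $b=b'=0$, and the second inequality is not needed. If $\eta_0$ is small, then $a'-b'\le2^{\chi_m+2\eps}a-2^{\chi_{m+1}-2\eps}b$, which gives (1).

If $\psi_m(v_p)>0$, then by (1) we have $a>b$ at all earlier times. During these times $a$ grows by a factor at most $2^{\chi_m+2\eps}$ per step. If $\psi_m(v_p)\le0$, then $b\ge a$ at all later times, and $b$ grows by a factor at least $2^{\chi_{m+1}-2\eps}$ per step. (For $m=\ell$ this case means $v_p=0$.) This gives (2).

For (3), put $\theta^2=\max\{2^{\chi_0+\eps},2^{-\chi_1+\eps}\}$. If the matrices are admissible, then the unique bounded solution is found by summing the stable parts of $\xi$ over the past and the unstable parts over the future. So $|u_{p'}|\le2\sum_{p''}\theta^{2|p'-p''|}|\xi_{p''}|$. In the norm $\|u\|=\sup_{p'}\theta^{|p-p'|}|u_{p'}|$ this gives $\|u\|\le C\|\xi\|$. In general, we move the difference between $A_p$ and an admissible matrix into the forcing term. Then $\|u\|\le C(\|\xi\|+\eta_0\theta^{-1}\|u\|)$, and (3) follows for small $\eta_0$.
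\end{proof}

\begin{lemma}\label{subsh}
Let $\Sigma$ be an irreducible vertex shift of positive entropy, and let $J,n_1\ge1$ and $\eps>0$. There are irreducible subshifts of finite type $\Sigma_1,\dots,\Sigma_J\subset\Sigma$ of entropy greater than $h(\Sigma)-\eps$, and an integer $n_0>n_1$, for which (B2) and (B3) hold.
\end{lemma}

\begin{proof}
Let $Y\subset\Sigma$ be a non-empty subshift with $h(Y)<h(\Sigma)$, and let $n$ be a large multiple of the period of $\Sigma$. At most $2^{n(h(Y)+h(\Sigma))/2+o(n)}$ words of length $n$ contain a word of $Y$ of length $\lfloor n/2\rfloor$. By Theorem~\ref{parry}, at least $2^{nh(\Sigma)-O(1)}$ closed paths of length $n$ at a given vertex contain no such word. Their concatenations contain no word of $Y$ of length $n$.

Hence, if we forbid the words of $Y$ of length $n$, we obtain a subshift of finite type with entropy at least $h(\Sigma)-O(1/n)$. It has an irreducible component of the same entropy. This component is disjoint from $Y$, so its entropy is smaller than $h(\Sigma)$.

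Start with a non-empty finite union $Y$ of periodic orbits which includes all those of period at most $n_1$. Repeat the construction $J$ times, each time adding the new component to $Y$. The resulting subshifts are pairwise disjoint and have no points of period at most $n_1$. By compactness, (B2) and (B3) hold for large $n_0$.
\end{proof}

\end{document}
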